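\documentclass[reqno]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
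\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}

\title[Serre's obstruction and split Jacobians]{Removing Serre's obstruction by an isogeny and applications to split Jacobians of plane quartics over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how Serre's obstruction varies inside a fixed isogeny class of abelian threefolds over $\FF_p$. For all large primes $p$, we show that every product of three elliptic curves whose traces satisfy $4p-t^2\ge p^{0.99}$ is isogenous to the Jacobian of a smooth plane quartic, apart from three explicit patterns of traces. In particular this holds for the cube of every such curve. We obtain a similar result for products of an elliptic curve and a simple surface. The main tool is a theorem on the quadratic characters of cubic polynomials that applies below the square-root barrier.
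\end{abstract}

\maketitle

\section{Introduction}

A basic problem on curves over finite fields is to decide which isogeny classes of abelian varieties contain a Jacobian. In genus $2$ it was solved in~\cite{hnr}. In genus $3$ one meets \emph{Serre's obstruction}: a principally polarized abelian threefold that is geometrically the Jacobian of a plane quartic is a Jacobian over the ground field only up to a quadratic twist, and this twist changes the sign of Frobenius. This is why the curves of~\cite{lauter}, built mostly from cubes of elliptic curves, are only known to have either very many or very few points. The obstruction can be evaluated on any given threefold~\cite{hlp,lrz,rit,hss}, and it can be controlled along special families in small characteristic~\cite{at,nr}. Its effect on the distribution of traces was found in the census of plane quartics by Lercier, Ritzenthaler, Rovetta and Sijsling~\cite{lrrs} and studied further in~\cite{bhlr}. These results do not say whether a prescribed isogeny class in large characteristic has a member on which the obstruction vanishes.

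The purpose of this paper is to answer this question, over large prime fields, for explicit families of non-simple isogeny classes. Let $E_1,E_2,E_3$ be elliptic curves over $\FF_p$ whose traces satisfy $4p-t_i^2\ge p^{0.99}$. We prove that \emph{$E_1\times E_2\times E_3$ is isogenous over $\FF_p$ to the Jacobian of a smooth plane quartic}, unless the traces follow one of three special patterns (Theorem~\ref{thm:split}). The first of these patterns is a true exception. No pattern affects cubes, so that in this range both $E^3$ and its quadratic twist are always isogenous to Jacobians. There is no averaging over $p$ or over the isogeny classes. The curves that we find lie in the closure of the stratum $\mathbf{C}_2$ of~\cite{lrrs}. We do not reach the extreme traces that matter for optimal curves (see Section~\ref{sec:remaining}).

The paper is organized as follows. In Section~\ref{sec:poly} we prove that $p^{0.96}$ cubic polynomials cannot all have the same Legendre symbols on a set of $p^{0.49}$ points (Theorem~\ref{thm:char}). Both sets are too small for the usual arguments based on the Weil bound. The proof belongs to the form of Stepanov's method initiated by Hanson and Petridis~\cite{hp}. For linear polynomials, the square-root barrier was recently broken in~\cite{paley}. From that work we take the idea of an auxiliary polynomial in three variables, two of which range over the same set, with a saving in the number of conditions coming from their product. To treat cubics, which form an unstructured subset of a three-dimensional space, we let these two variables move on curves of large genus. In Section~\ref{sec:biell} we show that when a varying elliptic curve is glued to a fixed $(1,2)$-polarized surface, Serre's obstruction is essentially a cubic polynomial, and that this cubic determines the surface up to bounded ambiguity. Finally, Section~\ref{sec:classes} constructs enough such surfaces in a given isogeny class and deduces our main results, Theorems~\ref{thm:split} and~\ref{thm:simple}.

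\medskip
\textit{Notations.} Throughout, $p$ is a prime larger than an absolute constant, and $k=\overline{\FF}_p$. The constants implied by $\ll$, $\gg$ and $O(\cdot)$ are absolute, and $o(1)$ refers to $p\to\infty$. We write $\cL(H)$ for the Riemann--Roch space of a divisor $H$. The square root of an element congruent to $1$ in a complete local ring is always the one congruent to $1$. A real number $x$ is called \emph{interior} if $4p-x^2\ge p^{0.99}$. This holds as soon as $|x|\le 2\sqrt p-p^{0.49}$.

\section{Families of cubic polynomials}\label{sec:poly}

\begin{theorem}\label{thm:char}
Let $S\subset\FF_p$ have at least $p^{0.49}$ elements. Let $\cF\subset\FF_p[T]$ be a set of monic squarefree polynomials of degree at most $3$. Suppose that for each $a\in S$ the Legendre symbol of $f(a)$ is non-zero and independent of $f\in\cF$. Then $\#\cF<p^{0.96}$.
\end{theorem}

The proof occupies the rest of this section. We assume that $\#\cF\ge p^{0.96}$ and put
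\[
d=\tfrac{p-1}{2},\qquad N=\lceil p^{0.49}\rceil,\qquad m=\lceil 4p/N\rceil,\qquad e=\lfloor N/50\rfloor,\qquad e'=\lceil 2N/5\rceil .
\]
We may suppose that $\#S=N$, and we let $\Pi(T)=\prod_{a\in S}(T-a)$. We keep only the members of $\cF$ of the most frequent degree. If this degree is less than $3$, we multiply them all by the same squarefree monic polynomial, with roots in $k\setminus\FF_{p^6}$. Then $\cF$ consists of at least $p^{0.96}/4$ monic squarefree cubics in $k[T]$, and there are $\varepsilon_a\in k^*$ such that
\begin{equation}\label{eq:hyp}
f(a)^d=\varepsilon_a\qquad\text{for all } a\in S,\ f\in\cF .
\end{equation}

\subsection{Curves through many polynomials}

\begin{lemma}\label{lem:curve}
Let $n\ge1$ be an integer with $n^3\le\#\cF$. There exist a smooth projective connected curve $U/k$, functions $x_1,x_2,x_3\in k(U)$ and a finite set $B\subset U(k)$ with the following properties, where $H$ is the sum of the polar divisors of the $x_i$ and $D=\deg H$.
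\begin{enumerate}
\item We have $1\le D\ll n^2$ and $\#B\gg nD$, and the genus of $U$ is $O(nD)$.
\item At each $b\in B$ the $x_i$ are regular, and $\prod_i(T-x_i(b))\in\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $n^3$ members of $\cF$ as points of $\mathbb{A}^3$ through their coefficients. They lie on a surface of degree at most $2n$. An irreducible component $F_1=0$ of this surface, of degree $d_1$ say, contains at least $d_1n^2/2$ of them. Keep $\lceil d_1n^2/2\rceil$ of these points. The polynomials of degree at most $4n$ modulo $F_1$ form a space of dimension greater than $2d_1n^2$. So our points also lie on a surface $F_2=0$ of degree at most $4n$ with $F_1\nmid F_2$. By B\'ezout's theorem, some irreducible component $\Gamma$ of $F_1=F_2=0$, of degree $D_0\le 8n^2$, contains at least $nD_0/8$ of them.

We bound the geometric genus $\gamma$ of $\Gamma$ by Castelnuovo's argument. A general plane section of $\Gamma$ is contained in a plane complete intersection of type $(\deg F_1,\deg F_2)$. It therefore imposes $D_0$ independent conditions on forms of any degree $j\ge 6n$. Hence the Hilbert function of the projective closure of $\Gamma$ is at least $(j-6n)D_0$ in degree $j$. For large $j$ it is at most $jD_0+1-\gamma$, so $\gamma\le 6nD_0+1$.

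Let $U$ correspond to the splitting field of the generic cubic over $k(\Gamma)$, and let the $x_i$ be the roots of this cubic. Then $U$ is a tame cover of degree at most $6$ of the normalization of $\Gamma$. It is branched only at poles of the coefficients and zeros of the discriminant, that is, at $O(D_0)$ points. Moreover $D_0\le D\le 18D_0$. We form $B$ by choosing one point of $U$ above each of our points of $\Gamma$.
\end{proof}

We apply the lemma twice. With $n_U=\lfloor p^{0.32}/2\rfloor$ we get $(U,x_i,B_U,H_U,D_U)$, and with $n_V=\lfloor p^{0.23}\rfloor$ we get $(V,z_i,B_V,H_V,D_V)$. From now on we write
\[
f(T)=\prod_i(T-x_i),\qquad g(T)=\prod_i(T-z_i),\qquad \cL_j=\cL(jH_U)\otimes\cL(jH_V)\subset k(U\times V),
\]
and $f_b,g_{b'}\in\cF$ are the specializations at $b\in B_U$ and $b'\in B_V$. Every non-constant $x_i$ has degree less than $p$, so it is separable. By Riemann--Hurwitz, its ramification indices $\rho_i(Q)$ satisfy
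\begin{equation}\label{eq:RH}
\sum_{Q\in U}(\rho_i(Q)-1)\ll n_UD_U .
\end{equation}
The analogous bound holds for the $z_i$.

We can thus shrink $B_U$ by a bounded factor and renumber the $x_i$ so that $x_1$ is non-constant and
\begin{equation}\label{eq:rho}
\rho_1(b)\le C_1,\qquad \rho_1(b)\le\rho_2(b),\ \rho_3(b)\qquad\text{for all } b\in B_U .
\end{equation}
Here $C_1$ is an absolute integer constant, and $\rho_i=\infty$ if $x_i$ is constant. We set
\[
r=\lceil p^{0.2}\rceil,\qquad L=2C_1r .
\]

\subsection{Construction of the auxiliary polynomial}

The functions $(f(a)g(a))^d$ depend on two variables. Nevertheless they satisfy many linear relations whose coefficients have degree about $p/N$, which is what a count of parameters would give in one variable.

\begin{lemma}\label{lem:rel}
There are $N-10$ vectors $(c_a)_{a\in S}$ with entries in $\cL_m$, linearly independent over $k(U\times V)$, such that
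\begin{equation}\label{eq:rel}
\sum_{a\in S}c_a\,(f(a)g(a))^d=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $w=fg$. For $q\in k(U\times V)[T]$ of degree less than $N$, define $c_a(q)$ by
\[
\Res_{T=a}\frac{q\,w^{d+m}}{\Pi^m}\,dT=c_a(q)\,w(a)^d .
\]
We have $N-1+6(d+m)\le Nm-2$, so there is no residue at infinity and \eqref{eq:rel} holds. The Taylor coefficients of $f^{d+m}$ at $a$ of order less than $m$ lie in $f(a)^d\cL(mH_U)$, and similarly for $g$. Hence $c_a(T^i)\in\cL_m$. It remains to show that the kernel of the linear map $q\mapsto(c_a(q))_a$ has dimension at most $10$.

Let $q$ be in this kernel. Since $m<p$ and all residues vanish, each principal part of $qw^{d+m}/\Pi^m$ is a derivative. By the Chinese remainder theorem there are polynomials $q_1,q_2$, depending linearly on $q$, with $\deg q_1<N(m-1)$ and
\[
\frac{q\,w^{d+m}}{\Pi^m}=\Bigl(\frac{q_1w^{d+m+1}}{\Pi^{m-1}}\Bigr)'+q_2w^{d+m}.
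\]
This means that
\[
q=\Pi wq_1'+\bigl((d+m+1)\Pi w'-(m-1)\Pi'w\bigr)q_1+\Pi^mq_2 .
\]
In particular $\deg q_2\le4$, so the condition $q_2=0$ defines a subspace of codimension at most $5$ in the kernel. On this subspace $q_1$ determines $q$. If $q_1\ne0$, then the coefficient of $T^{\deg q_1+N+5}$ on the right must vanish, which gives
\[
\deg q_1\equiv N(m-1)-6(d+m+1)\pmod p .
\]
As $\deg q_1<5p$, at most $5$ degrees are possible. So the subspace has dimension at most $5$.
\end{proof}

\begin{lemma}\label{lem:aux}
There is a non-zero solution of \eqref{eq:rel} with entries in $\cL_{101m}$ for which the polynomial
\[
P(T)=\Pi(T)\sum_{a\in S}\frac{\varepsilon_a^2c_a}{T-a}
\]
has degree at most $N-2$ and is divisible by $W=(T-x_2)^{e'}(T-x_3)^{e'}g(T)^e$.
\end{lemma}

\begin{proof}
Take a combination of the vectors of Lemma~\ref{lem:rel} with unknown coefficients in $\cL_{100m}$. For $i<N$, the remainder of $T^i$ modulo $W$ has coefficients in $\cL_N\subset\cL_m$. We therefore need $2e'+3e+1\le0.87N$ elements of $\cL_{102m}$ to vanish, each depending $k$-linearly on the unknowns. Since $n_U$ and $n_V$ are $o(m)$, Riemann--Roch gives $\dim\cL_j=(1+o(1))j^2D_UD_V$ for $j\ge m$. As $0.87\cdot102^2<100^2$, there are more unknowns than equations. By linear independence, a non-trivial solution gives a non-zero vector.
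\end{proof}

We fix such a polynomial $P\ne0$. Let $\nu\ge0$ be its order of vanishing at $T=x_1$, and let $\xi\ne0$ be its coefficient of $(T-x_1)^\nu$. Then
\begin{equation}\label{eq:xi}
\nu\le N-2e'\le N/5,\qquad \xi\in\cL_{102m}.
\end{equation}
We will show that $\xi$ has too many zeros.

\subsection{Separating the second variable}

For $y\in k$ with $g(y)\ne0$ in $k(V)$, write
\[
G(T)=\bigl(g(T)/g(y)\bigr)^{1/2}=\sum_{l\ge0}G_l\,(T-y)^l\in k(V)[[T-y]] .
\]
Let $H_y$ be the sum of the polar divisors of the three functions $1/(y-z_i)$. It has degree $D_V$. The $l$-th coefficients of $G$ and of $G^{-1}$ are polynomials of degree $l$ in these functions, so they lie in $\cL(lH_y)$.

\begin{lemma}\label{lem:sep}
There is a set $\cY\subset k$ with $\#\cY\ll n_V$ such that every $y\notin\cY$ satisfies $g(y)\ne0$ and has the following property. Let $R_0,\dots,R_{L-1}\in\cL(101mH_V+LH_y)$. Suppose that at each $b'\in B_V$ outside the support of $H_y$, the function $\sum_{l<L}G_l(b')R_l$ vanishes to order at least $e$. Then all the $R_l$ are zero.
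\end{lemma}

\begin{proof}
Number the $z_i$ so that $\deg z_1\ge D_V/3$. Let $\cY$ be the set of $y$ for which every point of $z_1^{-1}(y)$ is a zero of $z_1-z_2$ or of $z_1-z_3$. It contains the constant roots of $g$. There are $O(D_V)$ such zeros, so the analogue of \eqref{eq:RH} gives $\#\cY\cdot\deg z_1\ll n_VD_V$.

If $y\notin\cY$, there is a point of $V$ where $z_1=y$ and $z_2,z_3\ne y$. Since $\binom{1/2}{l}\ne0$ in $k$ for $l<L$, the function $G_l$ has the same valuation there as $(y-z_1)^{-l}$. Thus $G_0,\dots,G_{L-1}$ are linearly independent over $k$.

Suppose that the $R_l$ span a space of dimension $\delta\ge1$, with basis $q_1,\dots,q_\delta$, and write $\sum_lG_l\otimes R_l=\sum_i\widetilde G_i\otimes q_i$. Then $\widetilde G_1$ is a non-zero element of $\cL(LH_y)$. So for all but $O(LD_V)$ points $b'\in B_V$, our space contains a \emph{non-zero} function vanishing to order at least $e$ at $b'$. As $L=o(n_V)$, there are $\gg n_VD_V$ such points.

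The corresponding linear system has degree $(101m+L)D_V\ll p^{0.97}$. This is less than $p$, so the system is classical. Its ramification divisor then has degree $\delta(101m+L)D_V+\delta(\delta-1)(\gamma_V-1)$, where $\gamma_V$ is the genus of $V$, and it has multiplicity at least $e-\delta+1$ at each of our points~\cite[\S1]{sv}. Since $\delta\le L$, we obtain
\[
p^{0.72}D_V\ll (e-L)\,n_VD_V\ll LmD_V+L^2n_VD_V\ll p^{0.71}D_V ,
\]
which is absurd.
\end{proof}

\subsection{End of the proof}

Discard the points $b\in B_U$ with $x_1(b)\in\cY$. There are $O(n_VD_U)$ of them, so we still have $\#B_U\gg n_UD_U$.

\begin{proposition}\label{prop:vanish}
For each $b\in B_U$, the function $\xi$ vanishes to order at least $r$ along $\{b\}\times V$.
\end{proposition}

\begin{proof}
Let $s$ be a local parameter at $b$, and put
\[
x=x_1,\quad y=x_1(b),\quad \tau_i=x_i-x_i(b),\quad \tau=\tau_1,\quad \rho=\rho_1(b),\quad \mu=\rho(\nu+1).
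\]
The values $x_i(b)$ are distinct, and they lie outside $S$ by \eqref{eq:hyp}. We can therefore expand
\[
\frac{P(T)}{\Pi(T)}\prod_{i=2,3}\Bigl(1+\frac{\tau_i}{T-x_i}\Bigr)^{1/2}=(T-x)^\nu\sum_{j\ge0}\eta_j\,(T-x)^j ,
\]
where $\eta_j\in\cL(101mH_V)[[s]]$ and $\eta_0$ is $\xi$ times a unit of $k[[s]]$. For $\varphi$ in the ring $k(V)[[s,T-x]]=k(V)[[s,T-y]]$, define
\[
\langle\varphi\rangle=\Res_{T=x}\Bigl(1+\frac{\tau}{T-x}\Bigr)^{1/2}(T-x)^\nu\Bigl(\sum_{j\ge0}\eta_j(T-x)^j\Bigr)\varphi\;dT\in k(V)[[s]] .
\]
This functional is $k(V)[[s]]$-linear, and
\begin{equation}\label{eq:moments}
\langle(T-x)^l\rangle=\sum_{j\ge0}\binom{1/2}{\nu+1+l+j}\tau^{\nu+1+l+j}\eta_j .
\end{equation}
Since $T-y=(T-x)+\tau$, it follows that $\langle(T-y)^l\rangle\in s^{\mu+l}\cL(101mH_V)[[s]]$.

\smallskip
\textbf{Step 1: a residue identity.} Let $b'\in B_V$ lie outside the support of $H_y$, and let $s'$ be a local parameter at $b'$. We work in the ring $\Lambda=k[s,s']/(s^{\mu+L},s'^{\,e})$. Both exponents are less than $p$, so every $u\in\Lambda$ congruent to $1$ satisfies $u^p=1$, and hence $u^d=u^{-1/2}$. By \eqref{eq:hyp} we get $(f(a)g(a))^d=\varepsilon_a^2Z(a)$ in $\Lambda$ for all $a\in S$, where
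\[
Z(T)=\Bigl(\frac{f_b(T)\,g_{b'}(T)}{f(T)\,g(T)}\Bigr)^{1/2}
=\prod_{i}\Bigl(1+\frac{\tau_i}{T-x_i}\Bigr)^{1/2}\prod_i\Bigl(1+\frac{z_i-z_i(b')}{T-z_i}\Bigr)^{1/2}.
\]
Over $\Lambda$ these binomial series are finite sums, so $Z$ is a rational function of $T$. By \eqref{eq:rel}, the residues of $(PZ/\Pi)\,dT$ at the points of $S$ sum to zero. There is no residue at infinity, since $\deg P\le N-2$.

In $\Lambda$ we have $(z_i-z_i(b'))^e=0$. We also have $\tau_i^{e'+1}=0$ for $i=2,3$, because $\rho_i(b)(e'+1)\ge\mu+N/5\ge\mu+L$ by \eqref{eq:rho} and \eqref{eq:xi}. So the factor $W$ of $P$ clears all denominators of $Z$ other than powers of $T-x$. By partial fractions, the residue at $T=x$ vanishes. In other words, $\langle(g_{b'}/g)^{1/2}\rangle=0$ in $\Lambda$.

\smallskip
\textbf{Step 2: the whole functional vanishes.} Up to a unit independent of $T$, the series $(g_{b'}/g)^{1/2}$ equals $G(T)^{-1}\sum_lG_l(b')(T-y)^l$. Put $R_l=\langle(T-y)^lG^{-1}\rangle$. This series does not depend on $b'$, and it is divisible by $s^{\mu+l}$. Its coefficients of $s^j$ for $j<\mu+L$ involve only the first $L$ coefficients of $G^{-1}$, so they lie in $\cL(101mH_V+LH_y)$. Step~1 says that
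\[
\sum_{l<L}G_l(b')R_l\equiv0\pmod{(s^{\mu+L},s'^{\,e})}.
\]
Applying Lemma~\ref{lem:sep} to the coefficient of each power of $s$, we find that $R_l\equiv0\pmod{s^{\mu+L}}$ for all $l$. Given any $\varphi$, we expand $\varphi G$ in powers of $T-y$ and conclude that
\[
\langle\varphi\rangle\equiv0\pmod{s^{\mu+L}} .
\]

\smallskip
\textbf{Step 3: a Hankel determinant.} Take $\varphi=(T-x)^l$ with $l<r$, and divide \eqref{eq:moments} by $\tau^{\nu+1+l}$. Since $L-\rho l\ge\rho r$, we get
\[
\sum_{j<r}\binom{1/2}{\nu+1+l+j}\tau^j\eta_j\equiv0\pmod{\tau^r}\qquad(0\le l<r).
\]
Let $\alpha=\nu+\frac12$ and $\beta=\nu+2$. In terms of rising factorials, $\binom{1/2}{\nu+1+i}=(-1)^i\binom{1/2}{\nu+1}(\alpha)_i/(\beta)_i$. The classical evaluation of the Hankel determinant of the Jacobi weight reads
\[
\det\Bigl(\frac{(\alpha)_{l+j}}{(\beta)_{l+j}}\Bigr)_{0\le l,j<r}=\prod_{i=0}^{r-1}\frac{i!\,(\alpha)_i\,(\beta-\alpha)_i}{(\beta)_{i+r-1}} .
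\]
All the factors here, as well as $\binom{1/2}{\nu+1}$, are units modulo $p$, because $2(\nu+2r+2)<p$. Our linear system is therefore invertible, and $\eta_0\equiv0\pmod{\tau^r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Write $\xi$ in a basis of $\cL(102mH_V)$. Some coordinate is a non-zero element of $\cL(102mH_U)$, so it has $O(p^{0.51}D_U)$ zeros. By Proposition~\ref{prop:vanish} it has at least $r\cdot\#B_U\gg p^{0.52}D_U$ zeros, counted with multiplicity. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:prime}
The analogue of Theorem~\ref{thm:char} over $\FF_{p^2}$ is false, as is shown by $S=\FF_p$ and the irreducible cubics over $\FF_p$.
\end{remark}

\section{Families of bielliptic quartics}\label{sec:biell}

\subsection{Review: Serre's obstruction}

Let $\chi_{18}$ be the Siegel modular form of degree $3$ and weight $18$ that is, over $\CC$, a multiple of the product of the $36$ even theta constants. It is defined over $\ZZ$. For a suitable normalization, the following holds by~\cite{igusa} and~\cite{lrz}.

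\begin{theorem}\label{thm:serre}
Let $J$ be a principally polarized abelian threefold over a field $F$ of characteristic different from $2$, and let $\omega$ be a non-zero invariant $3$-form on $J$ over $F$. Then $\chi_{18}(J,\omega)$ vanishes if and only if $J$ is geometrically decomposable or a hyperelliptic Jacobian. It is a non-zero square in $F$ if and only if $J$ is the Jacobian of a smooth plane quartic over $F$.
\end{theorem}

\subsection{The obstruction along a pencil}

Let $c\in F[x]$ be a monic separable cubic, and let $Y$ be the complement of its roots in $\PP^1$. Let $M$ be the Galois module of order $4$ and exponent $2$ whose non-zero elements are permuted like these roots. For $a\in Y\setminus\{\infty\}$, consider the elliptic curve
\[
E_a:\ y^2=(x-a)\,c(x)
\]
with origin $(a,0)$. It comes with an isomorphism $E_a[2]\cong M$, and $Y$ is a form of the modular curve $Y(2)$. Indeed, given $E/F$ and an isomorphism $E[2]\cong M$, a unique M\"obius transformation carries the abscissas of the points of order $2$ to the corresponding roots of $c$. It is defined over $F$ and it sends $\infty$ to a point $a\in Y(F)$. If $a\ne\infty$, then $E$ is a quadratic twist of $E_a$.

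\begin{definition}
A \emph{gluing surface} for $M$ is an abelian surface $A/F$ with a polarization $\lambda$ such that $\ker\lambda\cong M$, and such that $(A,\lambda)$ is not geometrically a product of polarized elliptic curves. We always fix an isomorphism $\ker\lambda\cong M$.
\end{definition}

Give $E_a\times A$ the product of $\lambda$ with twice the principal polarization of $E_a$. The graph of $E_a[2]\cong\ker\lambda$ is maximal isotropic, so the quotient $J_a$ by this graph is principally polarized. Using $dx/y$ and a fixed invariant $2$-form on $A$, we obtain a function
\[
\Phi_A(a)=\chi_{18}(J_a,\omega_a)\in F[a,c(a)^{-1}] .
\]
If $E_a$ is replaced by its quadratic twist by $\delta\in F^*$, then this value is multiplied by $\delta^{9}$, up to squares. The divisor of zeros of $\chi_{18}$ does not depend on the twist, so it makes sense on all of $Y$. We denote it by $Z_A$.

\begin{proposition}\label{prop:cubic}
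Let $F$ be algebraically closed, of characteristic $0$ or of large characteristic. For every gluing surface $A$, the function $\Phi_A$ is non-zero and $Z_A$ is reduced of degree at most $3$. A given divisor equals $Z_A$ for only $O(1)$ isomorphism classes of gluing surfaces.
\end{proposition}

\begin{proof}
After a change of coordinate on $\PP^1$, we may fix $c=x^3-x$. Gluing surfaces with a level $3$ structure form a constructible subset of a moduli scheme of finite type over $\ZZ[1/6]$. Once a bound is fixed, all our assertions are constructible conditions. By Chevalley's theorem it is enough to prove them over $\CC$.

Let $\sigma$ be the involution of $J_a$ that acts as $1$ on $E_a$ and as $-1$ on $A$. It permutes the indecomposable factors of $J_a$. As $A$ is not a polarized product, it lies in a single one of these factors. As $\lambda$ is not principal, this factor has dimension $3$. Hence $J_a$ is the Jacobian of a smooth curve $C$, and by Torelli's theorem $\sigma$ comes from an involution of $C$ with quotient $E_a$.

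We now use the results of Barth~\cite[\S1]{barth}. The curve $C$ embeds in $\widehat A=J_a/E_a$ as a member of a pencil $\mathcal{P}$ of type $(1,2)$, which after translation does not depend on $a$. The pencil has four base points, and $-1$ preserves each of its members. Conversely, the Jacobian of every smooth member $C'$ is obtained by gluing $C'/\pm1$ to $A$. The translations preserving $\mathcal{P}$ form a group $K\cong(\ZZ/2)^2$ that acts faithfully on $\mathcal{P}$.

We thus get a map from the set of smooth members onto $Y$. By Torelli's theorem, two members with the same image are translates of each other, so the fibers are the $K$-orbits. The map therefore extends to the quotient morphism $\phi:\mathcal{P}\to\PP^1$ by $K$, which has three branch points. If $C$ has a hyperelliptic involution $\iota$, then $\sigma\iota$ acts trivially on $\widehat A$, so it is induced by a non-zero element of $K$. Conversely, a curve of genus $3$ with a fixed-point-free involution is hyperelliptic. So the support of $Z_A$ is the set of branch points of $\phi$ that lie in $Y$.

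At such a point, write $C$ as $y^2=q(x^2)$ with $\sigma(x,y)=(-x,y)$, and put $\omega_i=x^idx/y$. Exactly one even theta constant vanishes. By the heat equation, its differential on the Siegel space is the tangent cone of the theta divisor at its singular point, namely $\omega_0\omega_2-\omega_1^2\in\operatorname{Sym}^2H^0(C,\Omega^1)$ up to a non-zero scalar. The form $\omega_1$ comes from $E_a$, while $\omega_0$ and $\omega_2$ come from $\widehat A$. When $a$ moves, $A$ is constant and the period of $E_a$ has non-zero derivative. As the coefficient of $\omega_1^2$ is non-zero, the zero of $\chi_{18}$ is simple.

Finally, $Z_A$ leaves finitely many choices for the branch locus of $\phi$, and hence for $\phi$. The Kummer surface of $\widehat A$ is birational to the elliptic surface over $\mathcal{P}$ with fibers $C'/\pm1$, which has a section. This surface is a quadratic twist of the pullback of the family $E_a$ by $\phi$, with good reduction over $\phi^{-1}(Y)$. So there are finitely many choices for the Kummer surface. Now $\widehat A$ is recovered from its Kummer surface together with $16$ smooth rational curves on it, and a K3 surface has only countably many such curves. The fibers of $A\mapsto Z_A$ are therefore countable. As they are the fibers of a constructible map, they are finite of bounded cardinality.
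\end{proof}

\subsection{A criterion}

Let $t$ be an integer with $t^2<4p$, and let $\pi$ be a root of $x^2-tx+p$. We call an elliptic curve $E/\FF_p$ of trace $t$ \emph{minimal} if $\End_{\FF_p}(E)=\ZZ[\pi]$. The minimal curves form a torsor under $\Pic\ZZ[\pi]$, and for $n$ prime to $p$ they satisfy $E[n]\cong\ZZ[\pi]/n$ as Frobenius modules~\cite{waterhouse}. If $t$ is interior, then by Siegel's theorem their number is at least $p^{0.495-o(1)}$. Their $2$-torsion is the module
\[
M_t=\FF_2[x]/(x^2-tx+1),
\]
which depends only on the parity of $t$.

\begin{proposition}\label{prop:crit}
Let $E/\FF_p$ be an elliptic curve with interior trace $t$, and let $A_0/\FF_p$ be an abelian surface. Suppose that the isogeny class of $A_0$ contains at least $p^{0.97}$ isomorphism classes of gluing surfaces $(A,\lambda)$ for $M_t$. Then $E\times A_0$ is isogenous over $\FF_p$ to the Jacobian of a smooth plane quartic with an involution.
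\end{proposition}

\begin{proof}
Choose $c\in\FF_p[x]$ with $M\cong M_t$. Let $S_0$ be the set of $a\in\FF_p$ with $c(a)\ne0$ for which the twist of $E_a$ by some $\delta_a\in\FF_p^*$ has trace $t$. The minimal curves show that $\#S_0\ge p^{0.495-o(1)}$.

Gluing such a twist to one of our surfaces $A$ gives a principally polarized threefold isogenous to $E\times A_0$. If it is the Jacobian of a plane quartic, then $\sigma$ gives an involution of this quartic and we are done. Otherwise, Theorem~\ref{thm:serre} shows that
\begin{equation}\label{eq:bad}
\delta_a\Phi_A(a)\text{ is zero or a non-square, for all } a\in S_0 \text{ and all } A .
\end{equation}
By Proposition~\ref{prop:cubic} we have $\Phi_A=u_Af_A$, where $u_A$ is a unit of $\FF_p[a,c(a)^{-1}]$ and $f_A$ is monic, squarefree, prime to $c$ and of degree at most $3$. There are at most $16$ classes of units modulo squares, and we keep the surfaces that give the most frequent one. A polarized abelian surface has a bounded number of forms over $\FF_p$, so by the same proposition we are left with $\gg p^{0.97}$ distinct polynomials $f_A$.

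Choose a subset $S\subset S_0$ of size $\lceil p^{0.49}\rceil$ at random. Each $f_A$ has a root in $S$ with probability $o(1)$. So for some $S$, at least half of the $f_A$ have no root in $S$. By \eqref{eq:bad} these polynomials all have the same Legendre symbols on $S$. This contradicts Theorem~\ref{thm:char}.
\end{proof}

\section{Isogeny classes containing Jacobians}\label{sec:classes}

\subsection{Products of three elliptic curves}

\begin{theorem}\label{thm:split}
Let $p$ be a sufficiently large prime, and let $E_1,E_2,E_3$ be elliptic curves over $\FF_p$ whose traces satisfy $4p-t_i^2\ge p^{0.99}$. Suppose that none of the following holds.
\begin{enumerate}
\item Two of the traces are equal, and the third differs from them by $1$.
\item In some order, the traces form an arithmetic progression with difference $2^j$, where $j\ge0$.
\item There are two distinct traces $t_i\ne t_j$ with $\QQ\bigl(\sqrt{t_i^2-4p}\bigr)=\QQ\bigl(\sqrt{t_j^2-4p}\bigr)=\QQ(\sqrt{-3})$.
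\end{enumerate}
Then $E_1\times E_2\times E_3$ is isogenous over $\FF_p$ to the Jacobian of a smooth plane quartic. In particular, so is $E^3$ for every elliptic curve $E/\FF_p$ whose trace satisfies $4p-t^2\ge p^{0.99}$.
\end{theorem}

\begin{proof}
We can order the traces so that $t_1\equiv t_2\pmod2$ and $t_2-t_3$ is zero or has an odd prime factor. To see this, first suppose that exactly two traces have the same parity. Then we can only fail if both differ by $1$ from the third, which is excluded by (1) and (2). If all three have the same parity, we can only fail if all three differences are powers of $2$ up to sign, which is excluded by (2).

If $t_2\ne t_3$, let $\ell$ be an odd prime dividing $t_2-t_3$. Note that $\ell\le4\sqrt p<p$. If $t_2=t_3$, let $\ell\ll\log p$ be an odd prime not dividing $t_2^2-4p$. Consider pairs $(X_2,X_3)$ of minimal curves with traces $t_2,t_3$. Their $\ell$-torsion modules are both isomorphic to $R=\FF_\ell[x]/(x^2-t_2x+p)$. We claim that for at least half of the pairs there is a Galois isomorphism $\psi:X_2[\ell]\to X_3[\ell]$ that raises the Weil pairing to the power $-2$. The argument follows the gluing constructions in genus $2$, see~\cite{hnr}.

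If $\ell\nmid t_2^2-4p$, then the norm $R^*\to\FF_\ell^*$ is surjective and every pair works. Otherwise $t_2\ne t_3$, and $\ell$ divides both discriminants. For $i=2,3$, the map $\fa\mapsto\bigl(\frac{\Nm\fa}{\ell}\bigr)$ is then a character of $\Pic\ZZ[\pi_i]$, and it is non-trivial unless $\QQ(\pi_i)=\QQ(\sqrt{-\ell})$. The isogeny defined by an ideal $\fa$ prime to $\ell$ raises the Weil pairing to the power $\Nm\fa$. So the claim holds if one of these two characters is non-trivial. If both were trivial, then $\pi_3$ would be a unit multiple of $\pi_2$ or $\bar\pi_2$. By (3) this forces $t_3=-t_2$. Then $\ell$ divides $t_2$, and hence $4p$, which is impossible. This proves the claim.

For such a pair, give $X_2$ and $X_3$ the polarizations defined by divisors of degrees $2\ell$ and $\ell$. The graph of $\psi$ is isotropic for their product. The quotient $A$ by this graph inherits a polarization $\lambda$ with
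\[
\ker\lambda\cong X_2[2]\cong M_{t_1}.
\]
It contains $X_2$ and $X_3$ as complementary elliptic curves of degrees $2\ell$ and $\ell$. If $(A,\lambda)$ is geometrically a product, then the factors have degrees $1$ and $2$. The first factor $X_0$ is the only elliptic subgroup of degree $1$, so it is defined over $\FF_p$.

\smallskip
\textbf{The case $t_2\ne t_3$.} Here $X_2$ and $X_3$ are the only elliptic subgroups of $A$ over $\FF_p$. So $A$ is a gluing surface, and it determines the pair $(X_2,X_3)$.

\smallskip
\textbf{The case $t_2=t_3$.} If $A$ is a product, then the projections of $X_2$ and $X_3$ to $X_0$ are non-zero, since neither curve has degree $2$. They have degrees at most $2\ell$ and $\ell$. So $X_2$ and $X_3$ are linked by an isogeny of degree at most $2\ell^2$. For each $X_2$ this rules out only $\ell^{O(1)}$ curves $X_3$. Next, an elliptic subgroup of degree $\ell$ in $A$ is determined by its norm endomorphism. This endomorphism has length $O(\ell)$ for the integral positive definite Rosati form on $\End(A)$. Hence each $(A,\lambda)$ arises from at most $\ell^{O(1)}=p^{o(1)}$ pairs.

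\smallskip
In both cases we obtain at least $p^{0.99-o(1)}$ gluing surfaces for $M_{t_1}$, and Proposition~\ref{prop:crit} applies.
\end{proof}

\begin{remark}
In case (1), and in case (2) with $j=0$, the polynomial $\prod_i(x-t_i)$ splits into two factors with resultant $\pm1$. By a criterion of Serre (see~\cite{hl}), the isogeny class then contains no Jacobian. The other excluded triples are left undecided. At most six traces give the field $\QQ(\sqrt{-3})$, and none does when $p\equiv2\pmod3$.
\end{remark}

\subsection{Products with a simple surface}

Let $A_0/\FF_p$ be an ordinary absolutely simple abelian surface with Frobenius $\pi$. Put $\beta=\pi+\bar\pi$, $K=\QQ(\pi)$ and $K^+=\QQ(\beta)$, and let $\cO^+$ be the ring of integers of $K^+$.

\begin{theorem}\label{thm:simple}
Let $p$ be a sufficiently large prime, let $A_0$ be as above, and let $E/\FF_p$ be an elliptic curve of trace $t$. Suppose that $t$ and both conjugates of $\beta$ are interior, and that $\beta-t$ lies in a prime $\fp$ of $\cO^+$ of norm $2$. Then $E\times A_0$ is isogenous over $\FF_p$ to the Jacobian of a smooth plane quartic.
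\end{theorem}

For example, the condition at $2$ holds for every $t$ when the minimal polynomial of $\beta$ is congruent to $x^2+x$ modulo $2$.

\begin{proof}
We use the description of ordinary abelian varieties in~\cite{deligne,howe}. The varieties isogenous to $A_0$ correspond to the isomorphism classes of fractional $\ZZ[\pi,\bar\pi]$-ideals $\fa$ of $K$. Polarizations correspond to the forms $\Tr\bigl(\gamma x\bar y/(\pi-\bar\pi)\bigr)$ that are integral on $\fa$, where $\gamma\in K^+$ has certain prescribed signs at the real places. When the degree is prime to $p$, the kernel is the Frobenius module $\fa^\vee/\fa$, where $\fa^\vee$ is the dual lattice.

Let $\cO=\cO^+[\pi]$, and let $\fd$ be the different of $K^+$. For an invertible $\cO$-ideal $\fa$ we have $\fa^\vee=(\gamma\fd\bar\fa)^{-1}$. So if
\begin{equation}\label{eq:pol}
\gamma\,\fd\,\Nm_{K/K^+}(\fa)=\fp ,
\end{equation}
then we get a polarization with kernel $\fp^{-1}\fa/\fa\cong\cO/\fp\cO\cong M_t$. Since $A_0$ is absolutely simple, this is a gluing surface. Equation \eqref{eq:pol} has a solution $\gamma$ with the required signs exactly when $\Nm_{K/K^+}(\fa)$ lies in one particular narrow ideal class of $K^+$.

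The extension $K/K^+$ is ramified at some finite prime. Otherwise the ideal $(\beta^2-4p)$ would be a square, its norm would be a square, and $K$ would be biquadratic. This is impossible for an absolutely simple ordinary surface. By class field theory, the norm from $\Pic\cO$ to the narrow class group of $K^+$ is therefore surjective. So we obtain at least $\#\Pic\cO/(4h_{K^+})$ non-isomorphic gluing surfaces.

Write $(\beta^2-4p)=\ff^2\fd_{K/K^+}$, where $\ff$ is the conductor of $\cO$ and $\fd_{K/K^+}$ is the relative discriminant. The discriminant of $K$ is $p^{O(1)}$. The indices of the unit groups of $\cO^+$ and $\cO$ in that of $K$ are bounded. The class number formula for orders and the Brauer--Siegel theorem now give
\[
\frac{\#\Pic\cO}{h_{K^+}}\ \ge\ p^{-o(1)}\,\Nm(\ff)\,\Nm(\fd_{K/K^+})^{1/2}\ =\ p^{-o(1)}\,\Nm(4p-\beta^2)^{1/2}\ \ge\ p^{0.99-o(1)} .
\]
We conclude by Proposition~\ref{prop:crit}.
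\end{proof}

\subsection{Remaining cases}\label{sec:remaining}

The hypotheses of Theorems~\ref{thm:split} and~\ref{thm:simple} are unchanged when Frobenius is replaced by its negative. For the isogeny classes treated here, the asymmetry observed in~\cite{lrrs} can thus affect the number of curves, but not their existence. We end with the limits of the method.
\begin{enumerate}
\item We do not determine the maximal number of points of a curve of genus $3$. That problem involves $E^3$ with $4p-t^2\ll\sqrt p$. The elliptic curves and gluing surfaces then number only about $p^{1/4}$ and $p^{3/4}$, and Theorem~\ref{thm:char} does not apply.
\item Simple isogeny classes are not covered, since the proof needs an elliptic factor that varies independently of its complement.
\item Non-prime fields are not covered either. By Remark~\ref{rem:prime}, an extension to them has to take subfields into account.
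\item The lower bound for $p$ is effective in Theorem~\ref{thm:char}. In Theorems~\ref{thm:split} and~\ref{thm:simple} it is not, because we use Siegel's bound for class numbers.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{at} R.~Auer and J.~Top. Some genus 3 curves with many points. In \emph{Algorithmic Number Theory (ANTS V)}, Lecture Notes in Comput. Sci. 2369, 163--171. Springer, 2002.

\bibitem{barth} W.~Barth. Abelian surfaces with $(1,2)$-polarization. In \emph{Algebraic Geometry, Sendai 1985}, Adv. Stud. Pure Math. 10, 41--84, 1987.

\bibitem{bhlr} J.~Bergstr\"om, E.~W. Howe, E.~Lorenzo Garc\'ia and C.~Ritzenthaler. Refinements of Katz--Sarnak theory for the number of points on curves over finite fields. arXiv:2303.17825.

\bibitem{paley} \emph{Breaking the square-root barrier for Paley cliques and bilinear character sums}. Preprint, arXiv:2612.36673, 2026.

\bibitem{deligne} P.~Deligne. Vari\'et\'es ab\'eliennes ordinaires sur un corps fini. \emph{Invent. Math.} 8:238--243, 1969.

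\bibitem{hss} J.~Hanselman, S.~Schiavone and J.~Sijsling. Gluing curves of genus 1 and 2 along their 2-torsion. arXiv:2005.03587.

\bibitem{hp} B.~Hanson and G.~Petridis. Refined estimates concerning sumsets contained in the roots of unity. \emph{Proc. Lond. Math. Soc.} 122:353--358, 2021.

\bibitem{howe} E.~W. Howe. Principally polarized ordinary abelian varieties over finite fields. \emph{Trans. Amer. Math. Soc.} 347:2361--2401, 1995.

\bibitem{hl} E.~W. Howe and K.~E. Lauter. Improved upper bounds for the number of points on curves over finite fields. \emph{Ann. Inst. Fourier} 53:1677--1737, 2003.

\bibitem{hlp} E.~W. Howe, F.~Lepr\'evost and B.~Poonen. Large torsion subgroups of split Jacobians of curves of genus two or three. \emph{Forum Math.} 12:315--364, 2000.

\bibitem{hnr} E.~W. Howe, E.~Nart and C.~Ritzenthaler. Jacobians in isogeny classes of abelian surfaces over finite fields. \emph{Ann. Inst. Fourier} 59:239--289, 2009.

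\bibitem{igusa} J.~Igusa. Modular forms and projective invariants. \emph{Amer. J. Math.} 89:817--855, 1967.

\bibitem{lrz} G.~Lachaud, C.~Ritzenthaler and A.~Zykin. Jacobians among abelian threefolds: a formula of Klein and a question of Serre. \emph{Math. Res. Lett.} 17:323--333, 2010.

\bibitem{lauter} K.~Lauter, with an appendix by J.-P. Serre. The maximum or minimum number of rational points on genus three curves over finite fields. \emph{Compositio Math.} 134:87--111, 2002.

\bibitem{lrrs} R.~Lercier, C.~Ritzenthaler, F.~Rovetta and J.~Sijsling. Parametrizing the moduli space of curves and applications to smooth plane quartics over finite fields. arXiv:1403.0562.

\bibitem{nr} E.~Nart and C.~Ritzenthaler. Genus 3 curves with many involutions and application to maximal curves in characteristic 2. arXiv:0905.0546.

\bibitem{rit} C.~Ritzenthaler. Explicit computations of Serre's obstruction for genus-3 curves and application to optimal curves. \emph{LMS J. Comput. Math.} 13:192--207, 2010.

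\bibitem{sv} K.-O. St\"ohr and J.~F. Voloch. Weierstrass points and curves over finite fields. \emph{Proc. London Math. Soc.} 52:1--19, 1986.

\bibitem{waterhouse} W.~C. Waterhouse. Abelian varieties over finite fields. \emph{Ann. Sci. \'Ecole Norm. Sup.} 2:521--560, 1969.

\end{thebibliography}

\end{document}
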